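\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\VV}{\mathcal V}
\newcommand{\II}{\mathcal I}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\Leb}{Leb}

\title[Lower bounds for correlations of IETs]{Logarithmic lower bounds for the correlations of almost every interval exchange transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every IET $T$ of genus at least two, we show that the measure of $I\cap T^{-n}J$ is at least a negative power of $\log n$. This holds for all intervals $I,J$ and for every $n$ larger than a power of their inverse lengths. Both statements are optimal up to the exponents. We also prove a polynomially effective density theorem for every orbit of $T\times T$.
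\end{abstract}
\maketitle

\section{Introduction}
This paper determines, up to an exponent, how small the correlation of two intervals can be under a typical interval exchange transformation.

\begin{defn}
A \emph{permutation} $\pi$ is a pair of orderings of $\{1,\dots,d\}$, called the top row and the bottom row. Let $L$ be a positive vector with $\sum L_a=1$. The \emph{interval exchange transformation} (IET) $T=T_{L,\pi}$ cuts $[0,1)$ into half-open intervals of lengths $L_a$ in the top order and translates them into the bottom order.
\end{defn}

All permutations are irreducible, and `almost every' refers to Lebesgue measure on the length vectors.

\begin{defn}
Define an alternating form on $\R^d$ by $\Omega_\pi(e_a,e_{a'})=1$ if $a$ precedes $a'$ in the top row and follows it in the bottom row, and $\Omega_\pi(e_a,e_{a'})=0$ if the two rows order them alike. The \emph{genus} of $\pi$ is half the rank of $\Omega_\pi$.
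\end{defn}

Our main result is as follows.

\begin{thm}\label{corr}
Let $\pi$ have genus at least two. There is a constant $C$ such that for almost every $T=T_{L,\pi}$, all small enough $\epsilon>0$ and all intervals $I,J$ of length at least $\epsilon$,
$$\Leb(I\cap T^{-n}J)\geq \Big(\frac{\epsilon}{\log |n|}\Big)^{C}\qquad\text{for every } |n|\geq \epsilon^{-C}.$$
On the other hand, if $I$ and $J$ have disjoint closures, then for infinitely many $n$ we have $\Leb(I\cap T^{-n}J)\leq C(\log n)^{-1/d}$.
\end{thm}

A threshold polynomial in $1/\epsilon$ is unavoidable, because $T^nI$ is a union of at most $d|n|+1$ intervals. The same method treats every pair of orbits.

\begin{thm}\label{pairs}
Let $\pi$ have genus at least two. There is a constant $C$ such that the following holds for almost every $T=T_{L,\pi}$ and all small enough $\epsilon>0$. Let $R\geq\epsilon^{-C}$ and $N\geq R^2$. Then every pair $x,y\in[0,1)$ satisfies at least one of the following.
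\begin{enumerate}
\item There are $0\leq s,t\leq R$ with $|T^sx-T^ty|\leq (\log N)^C/N$.
\item For all intervals $I,J$ of length at least $\epsilon$,
$$\#\{0\leq t\leq N: T^tx\in I,\ T^ty\in J\}\geq R\Big(\frac{\epsilon}{\log R}\Big)^C.$$
\end{enumerate}
\end{thm}

\begin{cor}
For almost every IET of genus at least two and all large $n$, the image under $T^n$ of any interval of length $n^{-1/C}$ is $n^{-1/C}$ dense.
\end{cor}

\begin{rem}
Katok showed that no IET is mixing \cite{katok}. Veech showed that almost every IET is rigid \cite{veech2}, so the correlation of two disjoint intervals has lower limit zero. Almost every IET that is not a rotation is topologically weakly mixing \cite{NR} and weakly mixing \cite{AF}. In genus at least two, Avila, Forni and Safaee proved polynomial decay of the Ces\`aro averages of correlations \cite{AFS}. These results control most times $n$, and they say nothing about the remaining ones.

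Control of all large times begins with \emph{topological mixing}, which asks that $I\cap T^{-n}J$ be nonempty for all large $n$. No 3-IET has this property \cite{BC}, and Chaika constructed a 4-IET that does \cite{chaika}. The closest earlier work is that of Chaika and Fickenscher \cite{CF}. They proved topological mixing for a residual set in each non-degenerate Rauzy class on more than three letters, and they guessed that it holds almost everywhere. Theorem \ref{corr} contains that statement. Its point is to say how early the intersection appears and how large it stays. Likewise, Theorem \ref{pairs} is an effective form of the double minimality studied by King \cite{king} and Weiss \cite{weiss}. Its formulation is modelled on the theorem of Lindenstrauss and Mohammadi for unipotent flows \cite{LM}.
\end{rem}

\subsection{Outline of the argument}
From \cite{CF} we take the idea of comparing long repetitions of two blocks $w$ and $w'$ whose lengths are unrelated. There the number of repetitions exceeds the lengths of the blocks, and for almost every IET this happens only finitely often. We use a bounded number of repetitions, many times over.

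Suppose one orbit is repeating $w$ while another is repeating $w'$. By Parseval's identity, the correlation of two functions along these stretches is controlled by the spectral mass they share at frequencies that resonate with both lengths. This is true whatever the relative position of the stretches. We show that a Rauzy path from a fixed finite list makes this resonant mass a small fraction of all the shared mass. The obstruction comes from frequencies that nearly satisfy Veech's eigenvalue criterion \cite{veech2}, and we bound their mass with a Lyapunov function.

For short intervals the shared mass is initially huge. So we restrict the first function to the repetitions of $w$ and the second to the repetitions of $w'$. This halves the shared mass and costs a bounded factor in measure. After logarithmically many rounds, any two orbits that simultaneously repeat different blocks must visit $I\times J$ often. Finally, we show that two orbits that never do this nearly coincide up to a shift.

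\subsection{Structure of the paper}
Section \ref{prelim} recalls Rauzy induction. Section \ref{setup} introduces the Rauzy paths and the spectral quantities we use. Section \ref{round} carries out one round of the argument. Section \ref{recog} treats orbits that always repeat the same block. Section \ref{proofs} proves the theorems. The appendix proves two lemmas about Rauzy classes.

\section{Preliminaries}\label{prelim}
We write $\TT=\R/\Z$ and $\ee(x)=e^{2\pi ix}$, and for real $x$ we let $\|x\|$ be the distance to $\Z$. The letters $C,c$ denote positive constants that depend only on the Rauzy class and on the loop $\gamma$ fixed below. Other dependence is shown by subscripts.

\subsection{Rauzy induction}
See \cite{veech1,yoccoz} for the facts in this subsection. A step of Rauzy induction compares the last intervals of the two rows. The longer is the \emph{winner} and the shorter is the \emph{loser}. One shortens the domain on the right by the length of the loser and takes the first return map. The step is a \emph{top} or \emph{bottom} step according to the row that the winner ends. In the other row, the loser moves to the place just after the winner.

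At each moment $[0,1)$ is partitioned into $d$ Rokhlin towers $W_a$ over the intervals of the induced map. We view a tower as a word in the earlier towers through which it passes. A top step replaces $W_{\rm loser}$ by $W_{\rm loser}W_{\rm winner}$, and a bottom step replaces it by $W_{\rm winner}W_{\rm loser}$. Repeating the top step until the permutation recurs is a \emph{top cycle}. It appends the winner's word to the word of each letter that follows the winner in the bottom row. Bottom cycles are defined similarly.

For a path $\xi$ from $\pi$ to $\pi'$, let $M_\xi\in SL(d,\Z)$ be the matrix whose $a$-th column counts the letters in the new word $W_a$. Then
$$M_{\xi\xi'}=M_\xi M_{\xi'},\qquad \Omega_\pi(M_\xi u,M_\xi v)=\Omega_{\pi'}(u,v).$$
The heights of the towers form a covector $h$, which changes to $hM_\xi$. It starts as $(1,\dots,1)$, so it is always primitive. An IET with data $(L,\pi)$ translates its interval $a$ by $\Omega_\pi(e_a,L)$.

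After relabelling, every Rauzy class contains a permutation $\pi_*$ whose top row is $1,\dots,d$ and whose bottom row begins with $d$ and ends with $1$ \cite{rauzy}. Put $\Omega=\Omega_{\pi_*}$. Then $\Omega(e_1,e_a)=1$ for $a\neq1$, and $\Omega(e_a,e_d)=1$ for $a\neq d$. Let $\KK$ be the kernel of $\Omega$ and let $H$ be the space of covectors that vanish on $\KK$.

\subsection{Levels}\label{levels}
Fix a loop $\gamma$ at $\pi_*$ with these properties.
\begin{enumerate}
\item[($\gamma1$)] Every entry of $M_\gamma$ is at least $2$.
\item[($\gamma2$)] All the words of $\gamma$ begin with the same letter.
\item[($\gamma3$)] If the path of an IET begins with $\gamma$, each of its two-letter itineraries occurs in every word of $\gamma$.
\item[($\gamma4$)] Two occurrences of $\gamma$ in a path cannot overlap.
\end{enumerate}
A long initial loop in the path of a typical IET has the first three properties, and they persist when loops are added on either side. Adding one bottom cycle at the end and many top cycles at the start gives ($\gamma4$).

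A loop at $\pi_*$ is \emph{admissible} if it ends with $\gamma$. \emph{Level} $n$ is the moment when the path of $T$ completes its $n$-th occurrence of $\gamma$. Let $h^{(n)}$ be the heights at level $n$ and let $q_n$ be the largest of them. Let $C_0$ be the square of the largest ratio between entries of $M_\gamma$. Then $q_{n+1}\geq2q_n$ and $h^{(n)}_a\geq q_n/C_0$. So the base interval at level $n$ has length between $1/q_n$ and $C_0/q_n$.

We regard $L$ as random. Let $\FF_n$ be the $\sigma$-algebra generated by the path up to level $n$, and let $M_{n,n'}$ be the matrix of the path from level $n$ to level $n'$. We use three known facts.
\begin{enumerate}
\item[(F1)] Given $\FF_n$, the normalized length vector at level $n$ has density proportional to $h^{(n)}(L)^{-d}$ \cite{veech1}. This density lies between $c$ and $C$. So the path continues with a given admissible $\xi$ with probability at least $c\|M_\xi\|^{-d}$.
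\item[(F2)] There is $\alpha_0>0$ with $\E\big[\|M_{n,n+1}\|^{\alpha_0}\mid\FF_n\big]\leq C$ \cite{AGY}.
\item[(F3)] The products $M_{1,n}$ are almost surely Lyapunov regular with constant exponents \cite{zorich}. In genus at least two, at least two of the exponents on $H$ are positive \cite{forni}.
\end{enumerate}
By (F2) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{growth}
q_{n+1}\leq n^Cq_n\quad\text{and}\quad \log q_n\leq Cn\qquad\text{for all large }n.
\end{equation}

\subsection{Three lemmas}
From now on the genus is at least two. Let $\VV_s$ be the set of pairs $(u,v)$ in $\R^d$ that are independent modulo $\KK$ and satisfy $\Omega(u,v)=s$. For covectors $f,f'$ put $(f\wedge f')(u,v)=f(u)f'(v)-f(v)f'(u)$. The first two lemmas are proved in the appendix.

\begin{lem}\label{generic}
\textup{(a)} If $f\wedge f'\neq0$, then it does not vanish identically on any $\VV_s$.

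\textup{(b)} Take finitely many pairs $(u_i,v_i)\in\VV_{s_i}$ and polynomials $p_i$ that do not vanish identically on $\VV_{s_i}$. Then some admissible $\xi$ has $p_i(M_\xi u_i,M_\xi v_i)\neq0$ for all $i$.
\end{lem}

A covector $z$ at level $n$ is carried to $zM_{n,n'}$ at level $n'$. Let $\eta_{n'}(z)$ be the Euclidean distance from this covector to the line $\R h^{(n')}$.

\begin{lem}\label{drift}
There is $\alpha\in(0,1)$ such that for every $\FF_n$-measurable covector $z\notin\R h^{(n)}$ and every $j\geq1$,
$$\E\big[(\eta_n(z)/\eta_{n+j}(z))^\alpha\mid\FF_n\big]\leq Ce^{-cj}.$$
Moreover $\eta_n(z)/\eta_{n+j}(z)\leq C\|M_{n,n+j}\|^{2d}$ and $\E[\|M_{n,n+j}\|^{2d\alpha}\mid\FF_n]\leq C^j$.
\end{lem}

The third lemma is a standard drift estimate.

\begin{lem}\label{wait}
Let $X_j\geq0$ be adapted to a filtration $(\mathcal H_j)$, with $\E[X_{j+1}\mid\mathcal H_j]\leq X_j/2+1$. Let $E_j\in\mathcal H_{j+1}$ be events with $\PP(E_j\mid\mathcal H_j)\geq p$ on $\{X_j\leq4\}$. Given $\mathcal H_0$, the probability that none of $E_0,\dots,E_{j-1}$ occurs is at most $(X_0+2/p)e^{-c_pj}$.
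\end{lem}
\begin{proof}
Let $Y_j=X_j+2/p$ if none of $E_0,\dots,E_{j-1}$ occurs, and let $Y_j=0$ otherwise. Suppose $Y_j\neq0$. The conditional mean of $Y_{j+1}$ is at most $X_j/2+2/p-1$ when $X_j\leq4$, and at most $3X_j/4+2/p$ when $X_j>4$. In both cases it is at most $e^{-c_p}Y_j$.
\end{proof}

\section{Setup}\label{setup}
\subsection{A path with two kinds of runs}\label{runs}
There are letters $b,b'\notin\{1,d\}$ with $\Omega(e_b,e_{b'})\neq0$. Otherwise every $e_a-e_1-e_d$ with $1<a<d$ would lie in $\KK$, and $\Omega$ would have rank two. Fix such a $b$. Pairing with $e_{b'}$ and $e_1$ shows that $(e_1+e_d,e_b)\in\VV_0$.

Let $D_K$ be the following loop at $\pi_*$. Take bottom steps until $b$ is last in the top row. Then take $K$ top cycles. Then take bottom steps until $\pi_*$ recurs. Finish with $K$ top cycles.

In terms of the towers present before $D_K$, put $w=W_1W_d$ and $w'=W_b$. The first $K$ top cycles append $(w')^K$ to some of the words, and the last $K$ append $w^K$. We call these blocks \emph{$w'$-runs} and \emph{$w$-runs}. After $D_K$:
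\begin{itemize}
\item the word of $d$ is $w$, and it contains no run;
\item the word of $1$ is $W_1(w')^Kw^K$;
\item every other word consists of two old towers and at most two $w'$-runs, followed by one $w$-run.
\end{itemize}

\subsection{Common resonances}
For admissible loops $P_1,\dots,P_r$ write $u_i=M_{P_i}(e_1+e_d)$ and $v_i=M_{P_i}e_b$. If the path continues from level $n$ with $P_iD_K$, the blocks $w$ and $w'$ have lengths $h^{(n)}(u_i)$ and $h^{(n)}(v_i)$.

\begin{prop}\label{resonance}
For every $\delta>0$ there are admissible loops $\Theta,P_1,\dots,P_r$, an integer $Q$ and constants $C_1,\beta_1>0$ with the following property. Let $h=h'M_\Theta$ with $h'$ positive and $\max_a h_a=1$. Let $\chi$ be any covector and let $\beta\leq\beta_1$. Suppose that for each $i$ in a set $S$ of at least $\delta r$ indices there is $t_i\in[0,1]$ with
\begin{equation}\label{res}
\|(\chi+t_ih)(u_i)\|\leq\beta\quad\text{and}\quad\|(\chi+t_ih)(v_i)\|\leq\beta .
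\end{equation}
Then some $z\in Q^{-1}\Z^d$ satisfies $|\chi+t_ih-z|\leq C_1\beta$ for all $i\in S$.
\end{prop}

The proof uses two lemmas.

\begin{lem}\label{hstar}
There is a positive covector $h^*\in H$ that is injective on $\Q^d$ modulo $\KK$ and has the following property. For every neighborhood of its direction, some admissible $\Theta$ maps all positive covectors into that neighborhood.
\end{lem}
\begin{proof}
Let $y\notin\KK$. By Lemma \ref{generic}, the left Perron vector of $M_\gamma$ is nonzero on $M_\xi y$ for some admissible $\xi$. For large $j$, the entries of $M_\gamma^jM_\xi y$ are then all positive or all negative.

Enumerate $\Z^d\setminus\KK$ as $y_1,y_2,\dots$. Choose admissible $\xi_j$ inductively so that the entries of $M_{\xi_j\cdots\xi_1}y_j$ are all positive or all negative. The cones $\{hM_{\xi_j\cdots\xi_1}:h\geq0\}$ are nested. They shrink to a ray, since each $\xi_j$ contains $\gamma$. Let $h^*$ span this ray. Then $h^*(y_j)\neq0$ for all $j$. The invariant space $H$ contains the positive covector $\Omega(\cdot,e_d-e_1)$. So every cone meets $H$ nontrivially, and $h^*\in H$.
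\end{proof}

\begin{lem}\label{rational}
Suppose that for every rational pair $(u,v)\in\VV_0$ there is a real $t(u,v)$ such that $\chi+t(u,v)h^*$ is rational on $u$ and on $v$. Then $t(u,v)$ is unique and does not depend on the pair, and $\chi+th^*$ is a rational covector.
\end{lem}
\begin{proof}
Uniqueness holds because $h^*(u)/h^*(v)$ is irrational. Fix $u$. Take rational $v,v'$ that are $\Omega$-orthogonal to $u$, with $u,v,v'$ independent modulo $\KK$. Such vectors exist because the genus is at least two. Let $t_1,t_2,t_3$ be the values of $t(u,\cdot)$ at $v,v',v+v'$. The numbers $r_i=(t_i-t_3)h^*(u)$ are rational. So is $(t_1-t_3)h^*(v)+(t_2-t_3)h^*(v')$. Hence
$$r_1h^*(v)+r_2h^*(v')\in\Q h^*(u),$$
which forces $r_1=r_2=0$. It follows that $t(u,v)$ depends only on $u$, and by symmetry only on $v$. Any two rational vectors outside $\KK$ have a common partner in $\VV_0$. So $t$ is constant, and $\chi+th^*$ is rational on $\Q^d\setminus\KK$, hence on $\Q^d$.
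\end{proof}

\begin{proof}[Proof of Proposition \ref{resonance}]
Let $\nu$ be the dimension of the space of polynomial functions of degree at most $4$ on $\VV_0$. Take $r\geq\nu/\delta$. We choose $P_1,\dots,P_r$ inductively. For each set of fewer than $\nu$ earlier pairs $(u_j,v_j)$, fix a nonzero function in this space that vanishes on them. By Lemma \ref{generic} we can choose $P_i$ so that none of these functions vanishes at $(u_i,v_i)$. The evaluations at any $\nu$ of the pairs are then linearly independent. Thus
\begin{equation}\label{genpos}
\text{a polynomial of degree $\leq4$ vanishing at $\nu$ of the pairs vanishes on $\VV_0$.}
\end{equation}

First let $h=h^*$, normalized to have largest entry $1$, and let $\beta=0$. For a rational pair $(u,v)\in\VV_0$, a number $t(u,v)$ as in Lemma \ref{rational} exists if and only if
$$(\chi\wedge h^*)(u,v)\in\Q h^*(u)+\Q h^*(v).$$
This says that the three real numbers $(\chi\wedge h^*)(u,v)$, $h^*(u)$ and $h^*(v)$ are dependent over $\Q$. Expand them in a basis of $\R$ over $\Q$. The condition becomes the vanishing of $3\times3$ minors, which are rational polynomials of degree $4$ in $(u,v)$. It holds at $(u_i,v_i)$ for $i\in S$, so by \eqref{genpos} it holds at every rational pair. By Lemma \ref{rational} the $t_i$ are all equal and $z=\chi+t_ih^*$ is rational.

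In general we may assume that $\chi\in[0,1]^d$. The \emph{data} of a solution of \eqref{res} consist of $S$ and the nearest integers $k_i,k_i'$ in \eqref{res}. There are finitely many possible data. By compactness, if $h$ is close to $h^*$ and $\beta_1$ is small, the only data that occur are those that occur for $h=h^*$ and $\beta=0$. Choose $\Theta$ accordingly by Lemma \ref{hstar}. For each such set of data fix a rational $z$ with $z(u_i)=k_i$ and $z(v_i)=k_i'$ for $i\in S$. Let $Q$ be a common denominator of these $z$.

Put $f=\chi-z$. Then $f+t_ih$ is $O(\beta)$ on $u_i$ and $v_i$, so $(f\wedge h)(u_i,v_i)=O(\beta)$ for $i\in S$. By \eqref{genpos} and Lemma \ref{generic}(a), no nonzero decomposable form vanishes at all of these pairs. The decomposable forms of norm one are a compact set, so $|f\wedge h|=O(\beta)$. Hence $f+th=O(\beta)$ for some $t$. Evaluating at $u_i$, where $h(u_i)\geq1$, gives $t_i=t+O(\beta)$.
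\end{proof}

\subsection{Weights and shared mass}
\begin{defn}
A \emph{weight} at level $n$ is a function $F\geq0$ that is constant on the floors of level $n$ and whose mean on each tower of level $n$ lies in $[1,C_0]$.
\end{defn}
A weight remains a weight at all later levels. If $F\geq0$ is nonzero and is constant on the floors present when the $n$-th occurrence of $\gamma$ begins, then a multiple of $F$ is a weight at level $n$.

For a word $W$ in the towers, let $\widehat F_W(\omega)=\sum_tF_t\,\ee(t\omega)$, where $F_0,F_1,\dots$ are the successive values of $F$ along $W$. Divide $\TT$ into $q_n$ equal arcs, the \emph{windows} of level $n$. Let $I^+$ be the union of a window $I$ and its two neighbors. Given weights $F$ and $G$, put
$$\Phi_n(I)=\frac1{q_n}\max_a\sup_{I^+}|\widehat F_{W_a}|,\qquad \Psi_n(I)=\frac1{q_n}\max_a\sup_{I^+}|\widehat G_{W_a}|,$$
where the $W_a$ are the towers of level $n$. These numbers are at most $C_0$. We also regard $\Phi_n$ and $\Psi_n$ as step functions on $\TT$. The \emph{shared mass} of $E\subset\TT$ is
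$$\mu_n(E)=\sum_{I\cap E\neq\emptyset}\Phi_n(I)\Psi_n(I).$$

\begin{lem}\label{sieve}
If $n'>n$, then $\Phi_{n'}\leq C\Phi_n$, $\Psi_{n'}\leq C\Psi_n$, and $\mu_{n'}(E)\leq C\mu_n(E)$ for every $E$. The constant does not depend on $n'-n$.
\end{lem}
\begin{proof}
Write $q=q_n$ and $q'=q_{n'}$. Let $I$ be a window of level $n$. If a window $I'$ of level $n'$ meets $I$, then $I'^+\subset I^+$. The transform of $F$ along a tower of level $n'$ is $\sum_aS_a\widehat F_{W_a}$. Here $S_a(\omega)=\sum_j\ee(t_j\omega)$, where the $t_j$ are the starting times of the copies of $W_a$. There are at most $C_0q'/q$ of them, which gives the pointwise bounds.

The $t_j$ lie in $[0,q']$ and are $q/C_0$ separated. The mean value inequality for exponential sums \cite{MV} gives
$$\int_{I^+}\big(|S_a|^2+q'^{-2}|S_a'|^2\big)\leq Cq'/q^2.$$
On an arc of length $3/q'$, the supremum of $|S_a|^2$ is at most $Cq'$ times the integral of this integrand over the arc. So $\sum_{I'}\sup_{I'^+}|S_a|^2\leq C(q'/q)^2$, where the sum is over the $I'$ that meet $I$. Therefore $\sum_{I'}\Phi_{n'}(I')^2\leq C\Phi_n(I)^2$. The same holds for $\Psi$, and the Cauchy--Schwarz inequality finishes the proof.
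\end{proof}

The next lemma handles rational frequencies. Its use of return words follows Bufetov and Solomyak \cite{BS}.

\begin{lem}\label{gap}
Given $Q$ and $\delta$ there is $j$ with the following property. Suppose $F$ is a weight at some level, the path continues with $\gamma^j$, and $n$ is any later level. Then $\Phi_n(I)\leq\delta/Q$ for every window $I$ within $1/q_n$ of a nonzero point of $Q^{-1}\Z/\Z$.
\end{lem}
\begin{proof}
Let $\omega_0$ be such a point. At every level $\chi=\omega_0h$ is nonzero modulo $\Z^d$, because $h$ is primitive. Along a path $\xi$, the transforms at $\omega_0$ are multiplied by a twisted version of $M_\xi$. In it, each occurrence of a letter is counted with the phase $\ee(\chi(u))$, where $u$ counts the preceding letters.

Let $a_0$ be the first letter in ($\gamma2$). By ($\gamma1$), for every letter $a$, each word of $\gamma^2$ contains two occurrences of $a_0$ whose vectors $u$ differ by $M_\gamma e_a$. These vectors form a basis of $\Z^d$, so two of the phases are distinct $Q$-th roots of unity. Hence the moduli in row $a_0$ of the twisted matrix of $\gamma^2$ are smaller than those of $M_\gamma^2$ by at least $c_Q$. Multiplying on the left by the positive matrix $M_\gamma^2$, we see that the twisted matrix of $\gamma^4$ is bounded entrywise by $(1-c_Q')M_\gamma^4$.

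So at the level $n_1$ reached after $\gamma^{4j_1}$, every tower has $|\widehat F_W(\omega_0)|\leq C(1-c_Q')^{j_1}q_{n_1}$. The derivative of $\widehat F_W$ is at most $Cq_{n_1}^2$. If $n\geq n_1+j_1$, summing over the towers of level $n_1$ gives $\Phi_n(I)\leq C(1-c_Q')^{j_1}+C2^{-j_1}$. Take $j=5j_1$ with $j_1$ large.
\end{proof}

\subsection{A Lyapunov function}
Fix $Q$. Consider the covectors $z\in Q^{-1}\Z^d\setminus\R h^{(n)}$, modulo $\Z h^{(n)}$. The matrices $M_{n,n'}$ identify these sets at different levels. Let $\omega_n(z)h^{(n)}$ be the point of $\R h^{(n)}$ closest to $z$. Call $z$ \emph{active} at level $n$ if $\eta_n(z)<1$.

The column sums of $M_{n,n'}$ are at most $C_0q_{n'}/q_n$. So if $z$ is active at level $n$, then $|\omega_{n'}(z)-\omega_n(z)|\leq C/q_n$ for all $n'>n$. Let $I_n(z)\subset\TT$ be the arc with center $\omega_n(z)$ and radius $(2C+2)/q_n$, for this same $C$. Then
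\begin{equation}\label{nested}
I_{n'}(z)\subset I_n(z)\quad\text{if $z$ is active at level $n<n'$.}
\end{equation}
If $z$ is active and $I_n(z)$ meets the window containing $\omega$, then $z$ has a representative within bounded distance of $\omega h^{(n)}$. Therefore
\begin{equation}\label{count}
\sum_{z\text{ active}}\mu_n(I_n(z))\leq C_Q\,\mu_n(\TT).
\end{equation}
Define
$$U_n=\sum_{z\text{ active}}\eta_n(z)^{-\alpha}\mu_n(I_n(z)).$$
Since $z\wedge h^{(n)}$ is nonzero with entries in $Q^{-1}\Z$, we have $\eta_n(z)\geq c_Q/q_n$. So, whatever the weights are,
\begin{equation}\label{initial}
\mu_n(\TT)\leq Cq_n\quad\text{and}\quad U_n\leq C_Qq_n^2 .
\end{equation}

\begin{lem}\label{lyap}
There are $j_0$ and $B_Q$ with the following property. Let $F,G$ be $\FF_{n_0}$-measurable weights at level $n_0$ with $\mu_{n_0}(\TT)\leq B$, and let $n\geq n_0$.
\begin{enumerate}
\item For all $j\geq1$ we have $\E[U_{n+j}\mid\FF_n]\leq CU_n+B_QB$. If $j_0$ divides $j$, then $C$ can be replaced by $1/2$.
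\item Suppose the path follows an admissible $\xi$ from level $n$ to level $n'$. Let $F',G'$ be weights at level $n'$ with $\Phi'_{n'}\leq C\Phi_n$ and $\Psi'_{n'}\leq C\Psi_n$. Then $U'_{n'}\leq C_{\xi,Q}(U_n+B)$.
\end{enumerate}
Here primes mark the quantities formed from $F'$ and $G'$.
\end{lem}
\begin{proof}
Split $U_{n+j}$ according to whether $z$ is active at level $n$. If it is, then \eqref{nested} and Lemma \ref{sieve} give $\mu_{n+j}(I_{n+j}(z))\leq C\mu_n(I_n(z))$. By Lemma \ref{drift}, these terms have total conditional mean at most $Ce^{-cj}U_n$. If it is not, then $\eta_{n+j}(z)^{-\alpha}\leq C\|M_{n,n+j}\|^{2d\alpha}$. By \eqref{count} and Lemma \ref{sieve}, these terms have total conditional mean at most $C_QC^jB$. Choose $j_0$ with $Ce^{-cj_0}\leq1/2$ and iterate in blocks of $j_0$ levels. This proves (1).

For (2) use the same splitting. Now $\eta_n/\eta_{n'}\leq C_\xi$, and $\mu'_{n'}(E)\leq C_\xi\mu_n(E)$ for all $E$.
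\end{proof}

\section{One round of the argument}\label{round}
\subsection{What the runs give}
Suppose the path continues from level $n'$ with $D_K\gamma$ and arrives at level $n''$. Write $q=q_{n'}$. The lengths $\ell=|w|$ and $\ell'=|w'|$ lie in $[q/C_0,2q]$, and $cKq\leq q_{n''}\leq CKq$. Every run has length at least
$$\Lambda=Kq/C_0.$$
Each tower of level $n''$ contains a bounded number of runs, and at least one of each kind. Along any orbit, the gaps between consecutive runs have length at most $Cq$.

Let $F,G$ be weights at level $n'$. Put $\Delta(x)=(1+K\|x\|)^{-1}$ and
$$\II=Kq\int_{\|\omega\|>1/(4q)}\Phi_{n'}(\omega)\Psi_{n'}(\omega)\Delta(\ell\omega)\Delta(\ell'\omega)\,d\omega .$$
We will use that $|\sum_{i<j}\ee(ix)|\leq CK\Delta(x)$ for $j\leq K$. By the Cauchy--Schwarz inequality we also have
\begin{equation}\label{cs}
Kq\int_I\Delta(\ell\omega)\Delta(\ell'\omega)\,d\omega\leq C\qquad\text{for every arc $I$ of length $1/q$.}
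\end{equation}

\begin{lem}\label{select}
There are weights $F'\leq CF$ and $G'\leq CG$ at level $n''$ with $\Phi'_{n''}\leq C\Phi_{n'}$, $\Psi'_{n''}\leq C\Psi_{n'}$ and $\mu'_{n''}(\TT)\leq C(\II+1)$.
\end{lem}
\begin{proof}
Restrict $F$ to the $w$-runs and $G$ to the $w'$-runs. The restrictions have mean at least $c$ on each tower of level $n''$. So bounded multiples $F',G'$ of them are weights. The transform of $F'$ along a tower is a sum of boundedly many terms, each of modulus at most $CK\Delta(\ell\omega)|\widehat F_w(\omega)|$. Moving $\omega$ by $2/q_{n''}$ changes $\Delta(\ell\omega)$ by a bounded factor. Hence
$$\Phi'_{n''}(\omega)\leq C\Phi_{n'}(\omega)\Delta(\ell\omega),\qquad\text{and likewise}\qquad \Psi'_{n''}(\omega)\leq C\Psi_{n'}(\omega)\Delta(\ell'\omega).$$
Now $\mu'_{n''}(\TT)=q_{n''}\int\Phi'_{n''}\Psi'_{n''}$. The arc $\|\omega\|\leq1/(4q)$ contributes at most $C$, by \eqref{cs}.
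\end{proof}

\begin{defn}
Two orbits \emph{disagree} on a time interval if the interval has length between $\Lambda/20$ and $\Lambda$, and throughout it one orbit stays in a single $w$-run while the other stays in a single $w'$-run.
\end{defn}

\begin{lem}\label{test}
There is $c_0>0$ with the following property. Suppose $K$ is large, $\II\leq c_0$, and the orbits of $x$ and $y$ disagree on a time interval. Then $\sum_tF(T^tx)G(T^ty)\geq cKq$, where $t$ ranges over that interval.
\end{lem}
\begin{proof}
Say $x$ is in the $w$-run. The other case is the same. Let $f(t)=F(T^tx)$ on the complete copies of $w$ inside the interval, and let $f(t)=0$ elsewhere. Define $g$ from $G$, $y$ and $w'$ in the same way. Let $f_0$ and $g_0$ be obtained by replacing $f$ and $g$, on these copies, by their means. The means lie in $[1,C_0]$, so $\sum f_0g_0\geq\Lambda/40$ for large $K$. We compare $\sum fg$ with $\sum f_0g_0$ by Parseval's identity.

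First let $\|\omega\|>1/(4q)$. There $|\widehat f\,\widehat g|\leq CK^2q^2\Phi_{n'}\Psi_{n'}\Delta(\ell\omega)\Delta(\ell'\omega)$, which integrates to at most $CKq\,\II$. Also $|\widehat f_0\widehat g_0|\leq C\|\omega\|^{-2}$, which integrates to at most $Cq$.

Now let $\|\omega\|\leq1/(4q)$. All four transforms are at most $C\min(Kq,\|\omega\|^{-1})$. The transform of $f-f_0$ over one copy of $w$ vanishes at $0$, so it is at most $Cq^2\|\omega\|$. Summing over the copies multiplies it by at most $C/(q\|\omega\|)$. Thus $|\widehat f-\widehat f_0|\leq Cq$, and the same holds for $g$. So this arc contributes at most $Cq\log K$ to the difference.

Altogether $\sum fg\geq \Lambda/40-CKq\,\II-Cq\log K$.
\end{proof}

\subsection{Choosing the path}
Given $\delta>0$, take $\Theta$, $P_1,\dots,P_r$, $Q$ and $C_1$ from Proposition \ref{resonance}. Take $j$ from Lemma \ref{gap} and put $\Gamma=\gamma^j\Theta$.

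\begin{lem}\label{choice}
For all large enough $K$, depending on $\delta$, the following holds. Let $F,G$ be weights at level $n_0$ with $\mu_{n_0}(\TT)\leq B$, where $B\geq1$. Let $n_1\geq n_0$ satisfy $U_{n_1}\leq4B_QB$. Then there is an index $i$, determined by the weights and the path up to level $n_1$, such that continuing with $\Gamma P_iD_K\gamma$ gives $\II\leq C\delta B$. The constant $C$ does not depend on $\delta$.
\end{lem}
\begin{proof}
Let $n$ be the level reached after $\Gamma$. By Lemmas \ref{sieve} and \ref{lyap} we have $\mu_n(\TT)\leq CB$ and $U_n\leq C_\delta B$. Let $q^{(i)}$ be the largest height after a further $P_i$, so that $q^{(i)}\leq C_\delta q_n$. Choose $\beta\leq\beta_1$, depending only on $\delta$, so small that
$$C_1\beta<q_n/(4q^{(i)})\ \text{ for all }i,\qquad (C_1\beta)^\alpha U_n\leq\delta B .$$
Call a window of level $n$ \emph{$i$-resonant} if it contains a point $\omega_i$ with
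$$\|\omega_i\|>1/(4q^{(i)}),\qquad\|\omega_ih^{(n)}(u_i)\|\leq\beta,\qquad\|\omega_ih^{(n)}(v_i)\|\leq\beta .$$
Let $E_i$ be the union of the $i$-resonant windows.

Suppose a window is $i$-resonant for at least $\delta r$ indices, and let $\omega$ be its left endpoint. Apply Proposition \ref{resonance} with $h=h^{(n)}/q_n$ and $\chi=\omega h^{(n)}$. For any one of these indices we get $z\in Q^{-1}\Z^d$ with $|\omega_ih^{(n)}-z|\leq C_1\beta$. There are two cases.

If $z=\omega_0h^{(n)}$, then $Q\omega_0\in\Z$ because $h^{(n)}$ is primitive. Also $|\omega_i-\omega_0|<1/(4q^{(i)})$, so $\omega_0\notin\Z$. There are at most $4Q$ such windows. By Lemma \ref{gap} their total shared mass is at most $C\delta$.

If $z\notin\R h^{(n)}$, then $\eta_n(z)\leq C_1\beta$ and the window meets $I_n(z)$. The total shared mass of such windows is at most $(C_1\beta)^\alpha U_n\leq\delta B$.

Every other window lies in fewer than $\delta r$ of the sets $E_i$. Averaging over $i$, we find an index with $\mu_n(E_i)\leq C\delta B$. Continue with this $P_i$ to level $n'$. By \eqref{cs} and Lemma \ref{sieve}, the set $E_i$ contributes at most $C\mu_{n'}(E_i)\leq C\delta B$ to $\II$.

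Now let $I$ be a window of level $n$ outside $E_i$. At each point of $I$ in the domain of integration, one of the two factors $\Delta$ is at most $1/(K\beta)$. The integral of either factor over $I$ is at most $C(\log K)/(Kq_n)$. Also $\Phi_{n'}\Psi_{n'}\leq C\mu_n(I)$ on $I$. So all these windows together contribute at most $C_\delta B(\log K)/(K\beta)$. This is less than $\delta B$ for large $K$.
\end{proof}

We now fix the parameters. By Lemmas \ref{select} and \ref{choice}, the new shared mass is at most $C(C\delta B+1)$. Choose first $B_*\geq1$, and then $\delta$, so that this is at most $B/2$ whenever $B\geq2B_*$, and so that the bound on $\II$ is at most $c_0$ whenever $B\leq2B_*$. Then fix a large $K$. From now on $C$ and $c$ may depend on these choices.

\begin{prop}\label{oneround}
There is $C_2\geq1$ with the following property. Let $n_0$ be a stopping time. Let $F,G$ be $\FF_{n_0}$-measurable weights at level $n_0$ with $\mu_{n_0}(\TT)\leq B$ and $U_{n_0}\leq C_2B$, where $B\geq B_*$. Then there is a stopping time $n''$, at which the path has just completed $D_K\gamma$, such that $\PP(n''-n_0>j\mid\FF_{n_0})\leq Ce^{-cj}$ and:
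\begin{enumerate}
\item if $B>2B_*$, there are weights $F'\leq CF$ and $G'\leq CG$ at level $n''$ with $\mu'_{n''}(\TT)\leq B/2$ and $U'_{n''}\leq C_2B/2$;
\item if $B\leq2B_*$, then $\II\leq c_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $j_1$ be a multiple of $j_0$ that exceeds the number of levels in each of the loops $\Gamma P_iD_K\gamma$. Put $X_j=U_{n_0+jj_1}/(B_QB)$. Consider the event that $X_j\leq4$ and that the path continues from level $n_0+jj_1$ with the loop given by Lemma \ref{choice}. By (F1) and Lemma \ref{lyap}(1), Lemma \ref{wait} applies to these events. Let $n''$ be the end of the loop in the first event that occurs.

It remains to bound $U'_{n''}$. Lemma \ref{lyap}(2), applied from the level where the loop began, gives $U'_{n''}\leq CB$. This constant does not depend on $C_2$, so we may take $C_2=2C$.
\end{proof}

\section{Orbits that never disagree}\label{recog}
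Keep the notation of Section \ref{round}. A \emph{switch} is the start of a $w'$-run whose preceding run is a $w$-run. By Section \ref{runs}, this is the start of the first $w'$-run in a word produced by $D_K$. So the points at which a switch occurs form a union of floors.

Let $\sigma$ be the covector that counts these floors in each tower. Just after $D_K$ we have $\sigma_1=1$ and $\sigma_d=0$, while $h_d\geq q/C_0$ and $|h|\leq CKq$. Since $K$ is fixed, it follows that
\begin{equation}\label{sigma}
\eta_{n''}(\sigma)\geq c .
\end{equation}
Let $S_t(x)$ be the number of switches of the orbit of $x$ during $[0,t)$.

\begin{lem}\label{switches}
If the orbits of $x$ and $y$ do not disagree on any subinterval of $[0,N]$, then $|S_t(x)-S_t(y)|\leq2$ for all $t\leq N$.
\end{lem}
\begin{proof}
Define the \emph{type} of an orbit at time $t$ to be the kind of the last run that began by time $t$. Suppose the two types differ throughout a subinterval of $[0,N]$ of length $\Lambda/4$. This interval meets at most one gap of each orbit. Removing the gaps leaves at most three pieces. Since $K$ is large, the orbits disagree on one of them, which is a contradiction.

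The type is constant for time $\Lambda$ on each side of a switch. So each switch of one orbit in $[\Lambda/4,N-\Lambda/4]$ is within $\Lambda/4$ of a switch of the other. Switches of a single orbit are at least $2\Lambda$ apart, and the lemma follows.
\end{proof}

\begin{prop}\label{recognize}
There are a constant $C_3$ and a finite set of admissible loops with the following property. Let $n\geq n''$ and $\eta_n(\sigma)\geq C_3$. Then one of the loops, determined by $\sigma$ and the path up to level $n$, has the following effect if the path follows it from level $n$ to level $k$.

Let $N\geq30q_k$ and $\rho<1/q_k$. Suppose that $|S_t(x)-S_t(y)|\leq2$ for $t\leq N$. Suppose also that $\{T^tx:10q_k\leq t\leq N-10q_k\}$ meets every interval of length $\rho$. Then $|T^sx-T^ty|\leq\rho$ for some $0\leq s,t\leq20q_k$.
\end{prop}
\begin{proof}
\emph{The loop.} For letters $a,a'\neq d$ write $a\sim a'$ if $e_a-e_{a'}\in\KK+\R e_d$. Pairing with $e_1$ shows that the coefficient of $e_d$ is then an integer. Pairing with $e_1$ and $e_{b'}$ shows that $b\not\sim1$. We have $(e_a,e_d)\in\VV_1$, and $(e_a-e_{a'},e_d)\in\VV_0$ when $a\not\sim a'$.

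By Lemma \ref{generic}, for each nonzero decomposable form there is an admissible $P$ such that the form is nonzero on the images under $M_P$ of all these pairs. By compactness, finitely many $P$ suffice, with a uniform lower bound for forms of norm one. Apply this to $\sigma\wedge h^{(n)}$, whose norm is $\eta_n(\sigma)|h^{(n)}|$. At the level reached after $P$, put
$$d_a=\sigma_a-h_a\sigma_d/h_d=(\sigma\wedge h)(e_a,e_d)/h_d .$$
If $C_3$ is large, then
\begin{equation}\label{jumps}
|d_a|>4\ \text{ for }a\neq d,\qquad |d_a-d_{a'}|>4\ \text{ for }a\not\sim a'.
\end{equation}
The loop consists of $P$, then $\lceil20C_0\rceil$ top cycles, then one bottom cycle, and then $\gamma$.

For the rest of the proof we use the towers at the level reached after $P$. Let $\bar q$ be their largest height and let $L$ be their length vector. Call the towers other than $W_d$ \emph{breaks}. Because of the top cycles, consecutive breaks of an orbit are separated by a repetition of $W_d$ lasting at least $20\bar q$. The bases of the breaks fill an interval $[0,u)$. Because of the bottom cycle, $L_1>u/2$. Because of $\gamma$, every $L_a$ is at least $1/q_k$.

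\emph{Matching the breaks.} Put $p_x(t)=S_t(x)-t\sigma_d/h_d$. While the orbit of $x$ repeats $W_d$, this function has period $h_d$. Its mean over a period increases by $d_a$ across a break $W_a$. If both orbits repeat $W_d$ during a common subinterval of $[0,N]$ of length $\bar q$, their means differ by at most $2$.

Suppose $x$ has a break $W_a$ starting at a time $t\in[3\bar q,N-4\bar q]$. If no break of $y$ met $[t-\bar q,t+2\bar q)$, comparing the means before and after would give $|d_a|\leq4$. So some break $W_{a'}$ of $y$ meets this interval. Comparing the means on $[t-3\bar q,t-2\bar q)$ and $[t+3\bar q,t+4\bar q)$ gives $|d_a-d_{a'}|\leq4$. By \eqref{jumps}, $a\sim a'$. The same holds with $x$ and $y$ exchanged. So during $[10q_k,N-10q_k]$, consecutive breaks of $x$ are matched with consecutive breaks of $y$. Matched breaks have equivalent letters and start within $2\bar q$ of each other.

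\emph{Comparing the points.} Let $x_i,y_i\in[0,u)$ be the points at which the matched breaks start. The induced map translates interval $d$ by $\Omega(e_d,L)=-u$. So equivalent letters have the same translation modulo $u$. Hence $y_i-x_i$ is constant modulo $u$. Let $\theta\in(-u/2,u/2]$ represent it.

Let $Y$ be the union of the intervals of the letters $a\neq d$ with $a\not\sim1$. It contains interval $b$, and its diameter is less than $u/2$. We have $x_i\in Y$ if and only if $y_i\in Y$. If $\theta>0$, rotation by $\theta$ moves the rightmost subinterval of $Y$ of length $\min(\theta,1/q_k)$ out of $Y$. So no $x_i$ lies in this subinterval. If $\theta<0$, the same is true of the leftmost one. The density hypothesis now gives $|\theta|\leq\rho$.

Finally, every tower of level $k$ passes through interval $b$. So some $x_i\in Y$ occurs at a time in $[10q_k,12q_k]$. Then $y_i\in Y$ as well, and $|x_i-y_i|=|\theta|\leq\rho$.
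\end{proof}

\section{Proofs of Theorems \ref{corr} and \ref{pairs}}\label{proofs}
Both theorems follow from the next statement.

\begin{prop}\label{main}
There is $C_4$ such that the following holds for almost every $T$ and all large $m$. Let $A,A'$ be floors of level $m$, let $l>m$, and put $Z=(lq_{m+1})^{C_4}$. Then there is a level $k>l$ with $q_k\leq Zq_l$ such that all $x,y$ and all $N\geq(20q_k)^2$ satisfy one of the following.
\begin{enumerate}
\item There are $0\leq s,t\leq20q_k$ with $|T^sx-T^ty|\leq(\log N)^{C_4}/N$.
\item Some subinterval of $[0,N]$ of length at most $q_k$ contains at least $q_l/Z$ times $t$ with $(T^tx,T^ty)\in A\times A'$.
\end{enumerate}
\end{prop}
\begin{proof}
Condition on $\FF_{m+1}$, fix $A$, $A'$ and $l$, and put $\lambda=5\log(lq_{m+1})$. There are weights $F\leq q_{m+1}1_A$ and $G\leq q_{m+1}1_{A'}$ at level $m+1$. By \eqref{initial} and Lemmas \ref{sieve} and \ref{lyap}, we have $\mu_l(\TT)\leq Cq_{m+1}$ and $\E\, U_l\leq Cq_{m+1}^2$. So outside an event of probability $e^{-\lambda}$, both $\mu_l(\TT)$ and $U_l$ are at most $B=Cq_{m+1}^2e^\lambda$.

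Starting at level $l$, apply Proposition \ref{oneround} repeatedly, halving $B$ each time, until its case (2) has been used. This takes at most $C\lambda$ rounds. The final weights satisfy $F\leq e^{C\lambda}1_A$ and $G\leq e^{C\lambda}1_{A'}$, and the last round has $\II\leq c_0$.

Let $\sigma$ count the switches of the last round. Apply Lemma \ref{wait} to $4(C_3/\eta_n(\sigma))^\alpha$, with $n$ running through blocks of a fixed large number of levels. By \eqref{sigma}, Lemma \ref{drift} and (F1), the time until the loop of Proposition \ref{recognize} is completed has an exponential tail. Let $k$ be the level at its end.

Thus $k-l$ is a sum of at most $C\lambda$ waiting times. Each has a bounded exponential moment given its past. So $k-l\leq C\lambda$ outside an event of probability $e^{-\lambda}$. By (F2) and Markov's inequality, $q_k\leq e^{C\lambda}q_l$ outside a further event of probability $e^{-\lambda}$.

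There are at most $(dq_{m+1})^2$ pairs of floors, and $q_{m+1}\geq2^m$. So for given $m$ and $l$, the probability that some pair fails is at most $C8^{-m}l^{-5}$. This is summable over $m$ and $l$. Hence almost surely there is no failure once $m$ is large.

Now take $x$, $y$ and $N$. If the orbits disagree on a subinterval of $[0,N]$ with respect to the runs of the last round, then Lemma \ref{test} and the bounds on $F$ and $G$ give (2).

Otherwise Lemma \ref{switches} applies. Let $n$ be the largest level with $4q_{n+1}\leq N$. The orbit of $x$ passes through a whole tower of level $n+1$ during $[10q_k,N-10q_k]$, so it visits every floor of level $n$. It therefore meets every interval of length $\rho=2C_0/q_n$. By \eqref{growth} we have $\rho\leq(\log N)^C/N$, which is less than $1/q_k$ when $m$ is large. Proposition \ref{recognize} gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
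Let $m$ be the first level with $2C_0/q_m\leq\epsilon$. Then $I$ and $J$ contain floors $A$ and $A'$ of level $m$. By \eqref{growth}, $q_{m+1}\leq\epsilon^{-2}$ when $\epsilon$ is small. Let $l$ be the largest level with $20(lq_{m+1})^{C_4}q_l\leq R$. If $R\geq\epsilon^{-C}$ with $C$ large, then $l>m$. Also $l\leq\log_2R$. The maximality of $l$ and \eqref{growth} now give
\begin{equation}\label{final}
20q_k\leq R\quad\text{and}\quad q_l/Z\geq R(\epsilon/\log R)^C .
\end{equation}
Apply Proposition \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
By symmetry we may assume that $n>0$. Choose $A$, $A'$, $l$ and $k$ as in the last proof, with $R=n-1$. Fix any $x$ and put $y=T^nx$. Since $T$ has no periodic points and $20q_k<n$, we have $T^sx\neq T^ty$ for all $0\leq s,t\leq20q_k$. So alternative (1) of Proposition \ref{main} fails for large $N$, and (2) holds. We obtain an orbit segment of length at most $2n$ that contains $q_l/Z$ times $t$, together with the times $t+n$, such that $T^tx\in A$ and $T^{t+n}x\in A'$.

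Let $j$ be the first level at which all heights exceed $2n$. Consider the towers present at the start of the occurrence of $\gamma$ that ends at level $j+1$. Our segment lies in two consecutive such towers. By ($\gamma3$), this pair of towers occurs in every tower of level $j+1$. So each tower of level $j+1$ has at least $q_l/Z$ floors inside $A\cap T^{-n}A'$. The base has length at least $1/q_{j+1}$, and $q_{j+1}\leq n(\log n)^C$ by \eqref{growth}. With \eqref{final} we get
$$\Leb(I\cap T^{-n}J)\geq\frac{q_l}{Zq_{j+1}}\geq\Big(\frac{\epsilon}{\log n}\Big)^{C}.$$

We turn to the upper bound. Let $K_l=\lfloor l^{1/d}\rfloor$. By (F1), the path continues from level $l$ with $K_l$ top cycles and then $\gamma$ with conditional probability at least $c/l$. By L\'evy's form of the Borel--Cantelli lemma, this almost surely happens for infinitely many $l$.

At such a level, the intervals other than interval $d$ have total length $u\leq C_0/(K_lq_l)$. Put $n=h_d^{(l)}$. Then $T^nx=x-u$ for all $x$ in the tower $W_d$, except for those lying over a subinterval of length at most $u$. So this identity holds outside a set of measure $2uq_l\leq2C_0/K_l$. Once $u$ is less than the distance between $I$ and $J$, we get $\Leb(I\cap T^{-n}J)\leq2C_0/K_l$. Finally, $\log n\leq Cl$ by \eqref{growth}.
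\end{proof}

\section{Concluding remarks}
\begin{rem}
For intervals with disjoint closures, Theorem \ref{corr} places
$$\limsup_{n\to\infty}\frac{-\log\Leb(I\cap T^{-n}J)}{\log\log n}$$
between $1/d$ and $C$. We have not found its exact value. We expect it to be governed by the probability that the renormalized surface nearly degenerates to a torus or to a union of homologous cylinders.
\end{rem}

\begin{rem}
The genus hypothesis enters through the existence of pairs in $\VV_0$ and through the second positive exponent. Some such hypothesis is needed, since the lower bound of Theorem \ref{corr} fails for every 3-IET \cite{BC}.
\end{rem}

\appendix
\section{Two facts about Rauzy classes}
\subsection{Proof of Lemma \ref{generic}}
Part (b) is a form of the Zariski density of Rauzy--Veech groups, about which much more is proved in \cite{AMY,GR}. The version we need has a short proof.

(a) For $s\neq0$, rescaling the pairs in $\VV_s$ gives a dense set of pairs, so the claim is clear. Suppose $f\wedge f'$ vanishes on $\VV_0$. For $u\notin\KK$, the covector $(f\wedge f')(u,\cdot)$ then vanishes on the kernel of $\Omega(u,\cdot)$, so it is a multiple of $\Omega(u,\cdot)$. For a dense set of $u$ this multiple is nonzero, and so $\Omega(u,\cdot)$ lies in the span of $f$ and $f'$. This contradicts $\operatorname{rank}\Omega\geq4$.

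(b) Let $\mathcal G$ be the group generated by the transvections $\tau_u^t(v)=v+t\,\Omega(v,u)u$. We first show that
\begin{equation}\label{zariski}
\text{a polynomial that vanishes at $M_\xi$ for all admissible $\xi$ vanishes on $\mathcal G$.}
\end{equation}
The admissible matrices form a semigroup, so their Zariski closure in $GL(d,\R)$ is a group. It contains $\tau^1_{e_d}$, which is the matrix of the top cycle at $\pi_*$. It therefore contains the conjugates $\tau^1_{M_\xi e_d}$, and hence $\tau^t_{M_\xi e_d}$ for all real $t$. The directions of the vectors $M_\xi e_d$ are dense in the positive cone, because the cones along the path of almost every $L$ shrink to the ray through $L$. So the closure contains $\tau_u^t$ for all positive $u$, and hence for all $u$. This proves \eqref{zariski}.

Next we show that $\mathcal G$ is transitive on each $\VV_s$. If $\Omega(v,v')\neq0$, a transvection along $v'-v$ sends $v$ to $v'$. It fixes every $u$ with $\Omega(u,v)=\Omega(u,v')$. Two such moves carry any vector outside $\KK$ to any other. Now let $(u,v),(u,v')\in\VV_s$. The functions $\Omega(v,\cdot)$ and $\Omega(v',\cdot)$ are nonconstant on the hyperplane $\Omega(u,\cdot)=s$. So both are nonzero at some $v''$ in it, and two moves that fix $u$ carry $v$ to $v''$ and then to $v'$.

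It follows that each function $g\mapsto p_i(gu_i,gv_i)$ is nonzero somewhere on $\mathcal G$. Any finite subset of $\mathcal G$ lies in the image of a polynomial map from some $\R^j$ to $\mathcal G$. So the product of these functions is also nonzero somewhere on $\mathcal G$. Now apply \eqref{zariski}. \qed

\subsection{Proof of Lemma \ref{drift}}
For planes inside $H$ this is essentially an estimate of Avila and Forni \cite{AF}. We need it for all planes, since $h^{(n)}$ need not lie in $H$.

Consider IETs with permutation $\pi_*$, and let $M_n$ be the matrix of the path up to level $n$. Let $E(L)$ be the space of covectors $f$ with $\limsup\frac1n\log|fM_n|\leq0$. Its dimension is almost surely constant. By (F3), $E(L)\cap H$ has codimension at least two in $H$.

\emph{Each plane $\Pi$ of covectors satisfies $\Pi\cap E(L)=0$ almost surely.} Suppose this fails for some plane. By martingale convergence, (F1) and the equivariance of $E$, there are planes that meet $E(L)$ nontrivially with probability tending to $1$. By Fatou's lemma, a limit of these planes does so almost surely. Let $\mathcal P$ be the set of planes with this last property. It consists of the planes that meet every space in the support of the law of $E(L)$, so it is an algebraic set. Conditioning on an initial loop $\xi$ shows that $\mathcal P$ is invariant under the admissible $M_\xi$. By \eqref{zariski} it is invariant under $\mathcal G$.

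Take a plane in $\mathcal P$ with basis $f,f'$. By Lemma \ref{generic}(a) there is $(u,v)\in\VV_0$ with $(f\wedge f')(u,v)\neq0$. As $t\to\infty$, the image of this plane under $\tau_u^t\tau_v^t$ tends to the span of $\Omega(\cdot,u)$ and $\Omega(\cdot,v)$. By transitivity, this span lies in $\mathcal P$ for every $(u,v)\in\VV_0$. But for a typical $L$ there are independent covectors $f_1,f_2$ that vanish on every $u$ with $\Omega(\cdot,u)\in E(L)$. Choosing $(u,v)\in\VV_0$ with $(f_1\wedge f_2)(u,v)\neq0$ gives a span that meets $E(L)$ trivially. This is a contradiction.

\emph{The moment bound.} The planes that contain a nonzero nonnegative covector form a compact invariant set. For such a plane and a matrix $M$, put
$$\varphi(\Pi,M)=\|M\|\big/\big\|\textstyle\bigwedge^2M|_\Pi\big\| .$$
This function is submultiplicative along products. Since $\det M=1$, it lies between $\|M\|^{-1}$ and $C\|M\|^{2d}$. If $\Pi$ is spanned by $z$ and $h^{(n)}$, then $\eta_n(z)=|z\wedge h^{(n)}|/|h^{(n)}|$, and so
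$$\eta_n(z)/\eta_{n+j}(z)\leq\varphi(\Pi,M_{n,n+j}).$$
Together with (F2), this proves the last sentence of the lemma for $\alpha\leq\alpha_0/(2d)$.

A nonnegative covector grows at the top exponent. By the first part, almost surely every nonzero covector of $\Pi$ grows at a positive exponent. Lyapunov regularity then shows that $\frac1n\log\varphi(\Pi,M_n)$ converges almost surely to a limit that is at most $-c$. By (F2) these variables are uniformly integrable. So there is $j(\Pi)$ such that $\log\varphi(\Pi',M_{j(\Pi)})$ has mean at most $-1$ for all $\Pi'$ near $\Pi$, and for every density of $L$ allowed by (F1). By compactness, finitely many values of $j(\Pi)$ suffice. By (F2) and Taylor's formula, there is a small $\alpha$ for which $\varphi^\alpha$ has conditional mean at most $1-\alpha/2$ over each such block of levels.

Starting at level $n$, follow these blocks one after another, each time using the current plane. Stop after the last block that ends by level $n+j$. This is a stopping time, because the length of a block is known when it begins. At least $cj-1$ blocks have been completed, so $\varphi^\alpha$ has conditional mean at most $Ce^{-cj}$ at that time. The boundedly many remaining levels cost a constant factor, by (F2). \qed

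\begin{thebibliography}{99}
\bibitem{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).
\bibitem{AFS} A. Avila, G. Forni and P. Safaee, \emph{Quantitative weak mixing for interval exchange transformations}, arXiv:2105.10547.
\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem{AMY} A. Avila, C. Matheus and J.-C. Yoccoz, \emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups}, Math. Ann. 370 (2018).
\bibitem{BC} M. Boshernitzan and J. Chaika, \emph{Diophantine properties of IETs and general systems: quantitative proximality and connectivity}, arXiv:0910.5422.
\bibitem{BS} A. Bufetov and B. Solomyak, \emph{H\"older regularity for the spectrum of translation flows}, J. \'Ec. polytech. Math. 8 (2021).
\bibitem{chaika} J. Chaika, \emph{There exists a topologically mixing IET}, arXiv:0910.3986.
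\bibitem{CF} J. Chaika and J. Fickenscher, \emph{Topological mixing for some residual sets of interval exchange transformations}, arXiv:1304.8127.
\bibitem{forni} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem{GR} R. Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups: proof of the Zorich conjecture}, Invent. Math. 215 (2019).
\bibitem{katok} A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980).
\bibitem{king} J. King, \emph{A map with topological minimal self-joinings in the sense of del Junco}, Ergodic Theory Dynam. Systems 10 (1990).
\bibitem{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231 (2023).
\bibitem{MV} H. Montgomery and R. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. 8 (1974).
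\bibitem{NR} A. Nogueira and D. Rudolph, \emph{Topological weak-mixing of interval exchange maps}, Ergodic Theory Dynam. Systems 17 (1997).
\bibitem{rauzy} G. Rauzy, \emph{\'Echanges d'intervalles et transformations induites}, Acta Arith. 34 (1979).
\bibitem{veech1} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).
\bibitem{veech2} W. Veech, \emph{The metric theory of interval exchange transformations I}, Amer. J. Math. 106 (1984).
\bibitem{weiss} B. Weiss, \emph{Multiple recurrence and doubly minimal systems}, Contemp. Math. 215 (1998).
\bibitem{yoccoz} J.-C. Yoccoz, \emph{Continued fraction algorithms for interval exchange maps: an introduction}, Frontiers in Number Theory, Physics, and Geometry I, Springer, 2006.
\bibitem{zorich} A. Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier 46 (1996).
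\end{thebibliography}

\end{document}
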